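\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\DeclareMathOperator{\dist}{dist}
\newcommand{\kc}{\textsc{$k$-Center}}
\newcommand{\akc}{\textsc{Asymmetric $k$-Center}}
\newcommand{\eps}{\varepsilon}
\newcommand{\polyn}{\cdot n^{O(1)}}

\title{Constant-Factor Approximations for the $k$-Center Problem in Directed Transportation Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Travel times in a transportation network depend on the direction of travel, whereas the known constant-factor approximations for \kc{} on such networks assume symmetric distances. For general directed graphs the polynomial-time approximability of the problem is $\Theta(\log^* n)$, under a standard complexity assumption. We show that this barrier disappears on planar networks, and also when the number of centers is a parameter.

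Our main result is a polynomial-time $3$-approximation for \akc{} on planar directed graphs with arbitrary arc lengths. The same factor holds for every class of directed graphs that excludes a fixed minor. Hence, unless $\mathrm{P}=\mathrm{NP}$, a minor-closed class admits a constant-factor approximation if and only if it is not the class of all graphs.

We also give a $2$-approximation for arbitrary directed graphs that runs in deterministic $k^k\polyn$ time or in randomized $11^k\polyn$ time. No fixed-parameter algorithm has a smaller factor, unless $\mathrm{FPT}=\mathrm{W}[2]$. If a minor is excluded, the runtime drops to $2^{\eta k}\polyn$ for any fixed $\eta>0$.
\end{abstract}

\section{Introduction}

An instance of the \akc{} problem consists of a directed graph $G=(V,E)$ on $n$ vertices, positive rational arc lengths, and an integer $k\geq 1$. We write $\dist(u,v)$ for the length of a shortest directed path from $u$ to $v$, which is infinite if there is no such path, and we set $\dist(C,v)=\min_{u\in C}\dist(u,v)$. The task is to choose a set $C\subseteq V$ of at most $k$ \emph{centers} whose \emph{cost} $\max_{v\in V}\dist(C,v)$ is as small as possible. We assume that the optimum cost is finite. Since distances are not symmetric, each vertex has two balls of radius $r$,
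\[
B_v(r)=\{u\in V\mid \dist(v,u)\leq r\}
\quad\text{and}\quad
I_v(r)=\{u\in V\mid \dist(u,v)\leq r\},
\]
its \emph{out-ball} and its \emph{in-ball}. A set $C$ \emph{covers $X\subseteq V$ with radius $r$} if $X\subseteq\bigcup_{v\in C}B_v(r)$. This models, for example, the placement of ambulance stations. If the customers travel to the centers instead, one reverses all arcs.

The undirected \kc{} problem is the special case in which every arc has a reverse arc of the same length. It has a polynomial-time $2$-approximation~\cite{Gonzalez,HS}, and a smaller factor is NP-hard to achieve even on planar graphs~\cite{Plesnik}. Feldmann and Marx~\cite{FM} showed that the usual models of transportation networks do not help to compute the optimum, even when they are combined. The problem stays W[1]-hard on planar graphs of constant doubling dimension when $k$, the highway dimension, and the pathwidth are all parameters. The remaining question is therefore how well it can be approximated on such networks.

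The approximation algorithms surveyed in~\cite{FM} all treat the network as undirected. One-way streets, slopes, and rush-hour traffic violate this assumption, and without it the problem is much harder. For \akc{}, Panigrahy and Vishwanathan~\cite{PV} gave an $O(\log^* n)$-approximation, which Archer~\cite{Archer} improved to $O(\log^* k)$. Chuzhoy et al.~\cite{CGHKKKN} proved that the factor $\log^* n-O(1)$ cannot be beaten unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{\log\log n})$, and that no constant factor is possible unless $\mathrm{P}=\mathrm{NP}$. We are not aware of an earlier constant-factor approximation for planar directed graphs. Our main result provides one, with no assumption on how the lengths of opposite arcs are related.

\begin{thm}\label{thm:main}
For every fixed $h$ there is a deterministic polynomial-time $3$-approximation algorithm for \akc{} on $K_h$-minor-free directed graphs. In particular, this holds for planar directed graphs.
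\end{thm}

Here minors refer to the graph obtained by forgetting directions.

\begin{dfn}
A \emph{minor} of an undirected graph is obtained by deleting vertices and edges and by contracting edges. A directed graph is \emph{$K_h$-minor-free} if its underlying undirected graph does not have the complete graph $K_h$ as a minor.
\end{dfn}

Planar graphs are $K_5$-minor-free. A road network with a bounded number of overpasses, tunnels, and hubs of arbitrary degree is $K_h$-minor-free for some constant $h$. In Theorem~\ref{thm:main} only the runtime depends on $h$, while the approximation factor does not. Every minor-closed class other than the class of all graphs excludes some $K_h$. So the theorem and the lower bound of~\cite{CGHKKKN} together determine which minor-closed classes admit a constant-factor approximation, assuming $\mathrm{P}\neq\mathrm{NP}$.

Theorem~\ref{thm:main} does not settle the best polynomial-time factor. It lies between $2$ and $3$, and we leave its value open. We do obtain the optimum factor for \emph{parameterized approximation algorithms}, which may use $f(k)\polyn$ time for a computable function $f$. For these no assumption on the network is needed.

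\begin{thm}\label{thm:fpt}
A $2$-approximation for \akc{} can be computed
\begin{enumerate}
\item[(a)] on any directed graph, deterministically in $k^k\polyn$ time,
\item[(b)] on any directed graph, with probability at least $1/2$, in $11^k\polyn$ time, and
\item[(c)] on $K_h$-minor-free directed graphs, deterministically in $2^{\eta k}\polyn$ time, for any fixed $h$ and $\eta>0$.
\end{enumerate}
\end{thm}

Computing a $(2-\eps)$-approximation is W[2]-hard for parameter $k$ already on undirected graphs~\cite{Feldmann}. Thus, on general inputs, the directed and the undirected problem have the same parameterized approximability, although their polynomial-time approximabilities differ by an unbounded factor.

\subsection{Related work}

For undirected planar graphs, Marx and Pilipczuk~\cite{MP} solve \kc{} exactly in $n^{O(\sqrt k)}$ time, and Fox-Epstein et al.~\cite{FKS} give a bicriteria approximation scheme. Parameterized approximation schemes for undirected minor-free graphs follow from a bound on the $\eps$-scatter dimension~\cite{Abbasi,BP}. That bound fails once arcs have directions, even on a directed path. G{\o}rtz and Wirth~\cite{GW} showed that several variants of \akc{} have no approximation at all. For the variant in which the possible centers need not be covered themselves, this is true even on planar graphs. To see this, subdivide every edge of a planar \textsc{Vertex Cover} instance and direct all arcs towards the new vertices, which are the ones to be covered. Our algorithms therefore have to use that every possible center must also be covered.

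The proof of Theorem~\ref{thm:main} builds on two known ideas. Its first phase is a variant of the \emph{center capturing vertices} of Panigrahy and Vishwanathan~\cite{PV}, who also used that fewer centers suffice afterwards if the radius is increased. Its second phase is the local search of Chan and Har-Peled~\cite{CH} and Mustafa and Ray~\cite{MR}. Cohen-Addad et al.~\cite{CKM} analysed local search on undirected minor-free graphs by contracting Voronoi cells, and Browne and Chang~\cite{BC} use minor-preserving support graphs for metric domination. Lemmas~\ref{lem:connected} and~\ref{lem:local} carry this technique over to directed graphs. On its own, local search opens too many centers. The step that makes the two phases fit together is that after the first phase every remaining vertex is covered \emph{twice} with twice the optimum radius. Colouring a Voronoi graph then frees a constant fraction of the centers, which pays for the loss of local search. The proof of Theorem~\ref{thm:fpt} is elementary, but we are not aware of an earlier statement of it.

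\section{The algorithm}\label{sec:alg}

In this section and the next we prove Theorem~\ref{thm:main}. Fix $h$. There is an integer $\chi=O(h\sqrt{\log h})$ such that every $K_h$-minor-free graph has a proper colouring with $\chi$ colours~\cite{Kostochka,Thomason}.

The optimum cost is one of the at most $n^2$ finite values $\dist(u,v)$. All algorithms in this paper are run once for each such value $\rho$, and they return the cheapest set of at most $k$ centers that was found. It is thus enough to analyse the run in which $\rho$ is the optimum cost. We fix an optimum solution $O$, so that $|O|\leq k$ and $O$ covers $V$ with radius $\rho$.

\subsection{Construction of the center set}

The algorithm has two phases.

\paragraph{First phase.} Start with $P=\emptyset$. As long as there are vertices $t$ and $p$ with
\begin{equation}\label{eq:rule}
\dist(P,t)>2\rho
\qquad\text{and}\qquad
I_t(\rho)\subseteq B_p(\rho),
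\end{equation}
add $p$ to $P$. Here $\dist(\emptyset,t)=\infty$, and $p=t$ is allowed. Since $t\in I_t(\rho)$, we have $\dist(P,t)\leq\rho$ after such a step. Hence there are at most $n$ steps.

\paragraph{Second phase.} Let
\[
X=\{v\in V\mid \dist(P,v)>3\rho\}.
\]
Compute a set $L\subseteq V$ that covers $X$ with radius $2\rho$ and whose size is at most $1+1/\chi$ times the minimum possible. Lemma~\ref{lem:local} below does this in polynomial time. Return $P\cup L$.

\medskip
By the definition of $X$, the set $P\cup L$ has cost at most $3\rho$. We have to show that it contains at most $k$ vertices. For this we split the optimum solution according to the final set $P$ into
\[
O_1=\{o\in O\mid \dist(P,o)\leq\rho\}
\qquad\text{and}\qquad
O_2=O\setminus O_1 .
\]
We will charge $P$ to $O_1$ and $L$ to $O_2$.

\subsection{Every center of the first phase accounts for an optimum center}

\begin{lem}\label{lem:first}
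We have $|P|\leq|O_1|$.
\end{lem}
\begin{proof}
Consider a step in which $p$ is added because of the vertex $t$, and let $P'$ be the set constructed before this step. Some $o\in O$ satisfies $\dist(o,t)\leq\rho$. Since $\dist(P',t)>2\rho$, the triangle inequality gives $\dist(P',o)>\rho$. On the other hand $o\in I_t(\rho)\subseteq B_p(\rho)$. Thus each step increases the number of vertices $o\in O$ with $\dist(P,o)\leq\rho$, and this number is $|O_1|$ at the end.
\end{proof}

\subsection{The remaining vertices are covered twice}

\begin{lem}\label{lem:twice}
For every $t\in X$ there are two distinct centers $o,o'\in O_2$ with $\dist(o,t)\leq 2\rho$ and $\dist(o',t)\leq 2\rho$.
\end{lem}
\begin{proof}
For each $q\in I_t(\rho)$ choose $o_q\in O$ with $\dist(o_q,q)\leq\rho$. Then $\dist(o_q,t)\leq 2\rho$. If $o_q$ belonged to $O_1$, we would get
\[
\dist(P,t)\leq\dist(P,o_q)+\dist(o_q,t)\leq 3\rho,
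\]
contradicting $t\in X$. Hence $o_q\in O_2$ for every $q\in I_t(\rho)$.

The set $I_t(\rho)$ is non-empty. Suppose that all of these centers $o_q$ were the same vertex $o$. Then $I_t(\rho)\subseteq B_o(\rho)$. As $\dist(P,t)>3\rho\geq 2\rho$, the vertices $t$ and $p=o$ would satisfy~\eqref{eq:rule}, and the first phase would not have stopped. So at least two of the centers $o_q$ are distinct.
\end{proof}

Lemmas~\ref{lem:first} and~\ref{lem:twice} hold in every directed graph. The excluded minor enters only in the next section.

\section{Properties of Voronoi graphs}\label{sec:voronoi}

Throughout this section $G$ is $K_h$-minor-free. Fix a linear order on $V$, which we use to break ties.

\begin{dfn}
Let $Z\subseteq V$. The \emph{owner} of a vertex $v$ with $\dist(Z,v)<\infty$ is the first vertex $z\in Z$ that minimizes $\dist(z,v)$. The \emph{cell} of $z\in Z$ is the set of vertices it owns. The \emph{Voronoi graph} $\Gamma(Z)$ is the undirected graph on $Z$ in which two distinct vertices are adjacent if an arc of $G$, in either direction, joins their cells.
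\end{dfn}

Since arc lengths are positive, every $z\in Z$ owns itself.

\begin{lem}\label{lem:connected}
For every $Z\subseteq V$ the graph $\Gamma(Z)$ is $K_h$-minor-free. Moreover, for every $v\in V$ and finite $r\geq0$, the set $Z\cap I_v(r)$ is empty or induces a connected subgraph of $\Gamma(Z)$.
\end{lem}
\begin{proof}
Let $z$ own $v$, and let $u$ lie on a shortest path from $z$ to $v$. Suppose that $u$ is owned by some $z'\neq z$. Then $\dist(z',u)\leq\dist(z,u)$, and in case of equality $z'$ precedes $z$. Adding $\dist(u,v)$ to both sides shows that $\dist(z',v)\leq\dist(z,v)$, and again $z'$ precedes $z$ in case of equality. This contradicts that $z$ owns $v$. Hence the whole path lies in the cell of $z$, and each cell is connected in the underlying undirected graph. We obtain $\Gamma(Z)$ from that graph by deleting the vertices without an owner and contracting the cells. So $\Gamma(Z)$ is $K_h$-minor-free.

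For the second statement let $z\in Z\cap I_v(r)$, and consider a shortest path from $z$ to $v$. Each vertex $u$ of this path has an owner $z_u$, and
\[
\dist(z_u,v)\leq\dist(z_u,u)+\dist(u,v)\leq\dist(z,u)+\dist(u,v)=\dist(z,v)\leq r .
\]
The owners of consecutive vertices of the path are equal or adjacent in $\Gamma(Z)$. They therefore form a walk inside $Z\cap I_v(r)$ from $z$ to the owner of $v$. The end of this walk does not depend on $z$, which proves the statement.
\end{proof}

Our first use of this lemma shows that a set which covers everything twice can be thinned out by a constant fraction.

\begin{lem}\label{lem:thin}
Let $Z,X\subseteq V$ and $r\geq0$ be such that $|Z\cap I_v(r)|\geq 2$ for every $v\in X$. Then some subset of $Z$ of size at most $(1-1/\chi)|Z|$ covers $X$ with radius $r$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:connected} the graph $\Gamma(Z)$ can be coloured with $\chi$ colours, and so it has an independent set $J$ with $|J|\geq|Z|/\chi$. For $v\in X$ the set $Z\cap I_v(r)$ is connected in $\Gamma(Z)$ and has at least two vertices. It thus contains both ends of an edge, and one of them is not in $J$. Hence $Z\setminus J$ covers $X$ with radius $r$.
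\end{proof}

Our second use is the analysis of local search. It relies on the following division into small regions. It is due to Frederickson~\cite{Frederickson} for planar graphs, and extends to minor-free graphs by the separator theorem of Alon, Seymour, and Thomas~\cite{AST} (see~\cite{CKM}).

\begin{lem}[\cite{Frederickson,AST}]\label{lem:division}
For every $h$ and $\gamma>0$ there is an integer $s$ with the following property. Every $K_h$-minor-free graph on $m$ vertices has vertex subsets $W_1,\ldots,W_\ell$, each of size at most $s$, such that every vertex lies in some $W_i$, both ends of every edge lie in a common $W_i$, and
\[
\sum_{i=1}^{\ell}|\partial W_i|\leq\gamma m,
\qquad\text{where }\partial W_i=W_i\cap\bigcup_{j\neq i}W_j .
\]
\end{lem}

\begin{lem}\label{lem:local}
Fix $h$ and $0<\eps\leq1$. Given $X\subseteq V$ and $r\geq0$, one can compute in polynomial time a set that covers $X$ with radius $r$ and has size at most $1+\eps$ times the minimum.
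\end{lem}
\begin{proof}
Let $s$ be given by Lemma~\ref{lem:division} for $\gamma=\eps/8$. Start with $L=X$. As long as there are sets $A\subseteq L$ and $A'\subseteq V$ with $|A'|<|A|\leq s$ such that $(L\setminus A)\cup A'$ covers $X$ with radius $r$, replace $L$ by this set. Each step makes $L$ smaller and can be found in $n^{O(s)}$ time.

Let $L$ be the final set and let $L^*$ be a smallest set covering $X$ with radius $r$. Call the vertices of $R=L\setminus L^*$ \emph{red} and those of $Q=L^*\setminus L$ \emph{blue}. Apply Lemma~\ref{lem:division} to $\Gamma(R\cup Q)$, which has $m=|R|+|Q|$ vertices, and set
\[
A_i=R\cap(W_i\setminus\partial W_i)
\qquad\text{and}\qquad
A'_i=Q\cap W_i .
\]

We claim that $(L\setminus A_i)\cup A'_i$ covers $X$ with radius $r$. Let $v\in X$ be a vertex that $L\setminus A_i$ does not cover. Then the non-empty set $L\cap I_v(r)$ is contained in $A_i$. In particular $I_v(r)$ contains a red vertex and no vertex of $L\cap L^*$. As $L^*$ covers $v$, the in-ball also contains a blue vertex. By Lemma~\ref{lem:connected} it therefore contains a red vertex and a blue vertex that are adjacent in $\Gamma(R\cup Q)$. The red one belongs to $A_i$, so $W_i$ is the only set of the division that contains it. Consequently the blue one lies in $W_i$, and thus in $A'_i$. This proves the claim.

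Since $|A_i|\leq s$ and no further step was possible, $|A_i|\leq|A'_i|$ for every $i$. Summing over $i$ gives
\[
|R|\leq\sum_i|A_i|+\gamma m\leq\sum_i|A'_i|+\gamma m\leq|Q|+2\gamma m .
\]
Hence
\[
|R|\leq\frac{1+2\gamma}{1-2\gamma}\,|Q|=\frac{4+\eps}{4-\eps}\,|Q|\leq(1+\eps)|Q| ,
\]
and adding $|L\cap L^*|$ yields $|L|\leq(1+\eps)|L^*|$.
\end{proof}

For $X=V$ and $r=\rho$, Lemma~\ref{lem:local} attains the optimum cost with at most $(1+\eps)k$ centers. We can now show that the algorithm of Section~\ref{sec:alg} needs no additional centers.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both phases run in polynomial time, and $P\cup L$ has cost at most $3\rho$. By Lemma~\ref{lem:twice} we may apply Lemma~\ref{lem:thin} with $Z=O_2$ and $r=2\rho$. It shows that $X$ can be covered with radius $2\rho$ by at most $(1-1/\chi)|O_2|$ vertices. The set computed in the second phase therefore satisfies
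\[
|L|\leq\Big(1+\frac1\chi\Big)\Big(1-\frac1\chi\Big)|O_2|\leq|O_2| .
\]
Together with Lemma~\ref{lem:first} this gives $|P\cup L|\leq|O_1|+|O_2|\leq k$.
\end{proof}

\section{An algorithm for general directed graphs}\label{sec:fpt}

In this section we prove Theorem~\ref{thm:fpt}. As before, $\rho$ is the optimum cost and $O$ is an optimum solution. The algorithms first compute a set of centers that may be too large, and then search among its subsets. This works for the following reason.

\begin{lem}\label{lem:subset}
If $S\subseteq V$ covers $O$ with radius $\rho$, then $S$ has a subset of size at most $k$ and cost at most $2\rho$.
\end{lem}
\begin{proof}
For each $o\in O$ pick one vertex $s_o\in S$ with $\dist(s_o,o)\leq\rho$. Then $B_o(\rho)\subseteq B_{s_o}(2\rho)$, and the balls $B_o(\rho)$ together contain $V$.
\end{proof}

Although $O$ is unknown, every set that covers $V$ with radius $\rho$ covers $O$. The cost of a given subset can be evaluated in polynomial time, so it remains to bound the number of subsets that have to be tried.

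\begin{proof}[Proof of Theorem~\ref{thm:fpt}]
We may assume that $k\leq n$.

(a) The greedy algorithm for \textsc{Set Cover}~\cite{Vazirani}, applied to the out-balls of radius $\rho$, returns a set $S$ that covers $V$ with radius $\rho$ and has size at most $ky$, where $y=1+\ln n$. We try all subsets of $S$ of size at most $k$. Using $y^k\leq k!\,e^y$ and $k!\leq e\sqrt k\,(k/e)^k$, their number is at most
\[
(ey)^k\leq e^k\,k!\,e^{y}\leq e^2\sqrt{k}\,k^k\,n .
\]
By Lemma~\ref{lem:subset} one of them has cost at most $2\rho$.

(b) Compute a solution to the linear program
\[
\sum_{u\in V}x_u\leq k,
\qquad
\sum_{u\in I_v(\rho)}x_u\geq1\quad\text{for all }v\in V,
\qquad
0\leq x\leq1 .
\]
It is feasible, since the indicator vector of $O$ satisfies it. In one \emph{trial} we put each vertex $u$ into $S$ independently with probability $x_u$. If $|S|<3k$, we try all subsets of $S$ of size at most $k$. Their number is at most
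\[
\sum_{i\leq k}\binom{3k}{i}\leq 2^k\sum_{i=0}^{3k}\binom{3k}{i}2^{-i}=(27/4)^k .
\]

For each $o\in O$, the set $S$ meets $I_o(\rho)$ with probability
\[
1-\prod_{u\in I_o(\rho)}(1-x_u)\geq1-1/e .
\]
These at most $k$ events are increasing in $S$. By Harris's inequality~\cite{Harris}, increasing events of independent random choices hold simultaneously with at least the product of their probabilities. So $S$ covers $O$ with radius $\rho$ with probability at least $(1-1/e)^k$. By Markov's inequality,
\[
\Pr[\,|S|\geq3k\,]\leq 27^{-k}\,\mathbb{E}\big[3^{|S|}\big]
=27^{-k}\prod_{u\in V}(1+2x_u)\leq(e^2/27)^k\leq\tfrac12(1-1/e)^k ,
\]
where the last step uses $e^2/27<0.28$ and $1-1/e>0.63$. By Lemma~\ref{lem:subset}, a trial thus finds a solution of cost at most $2\rho$ with probability at least $\frac12(1-1/e)^k$. Among $\lceil2(1-1/e)^{-k}\rceil$ independent trials, one succeeds with probability at least $1-1/e>1/2$. The total runtime is at most $11^k\polyn$, because $\frac{27}{4}/(1-1/e)<11$.

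(c) Choose $0<\eps\leq1$ so small that $\eps^{-\eps}(1+\eps)^{1+\eps}\leq2^{\eta}$. This is possible since the left-hand side tends to $1$ as $\eps\to0$. By Lemma~\ref{lem:local} we obtain in polynomial time a set $S$ of size at most $(1+\eps)k$ that covers $V$ with radius $\rho$. If $|S|\leq k$ we return it. Otherwise, by Lemma~\ref{lem:subset}, some subset of $S$ of size exactly $k$ has cost at most $2\rho$. Such a subset arises by deleting at most $\eps k$ vertices from $S$, and the number of ways to do so is at most
\[
\sum_{i\leq\eps k}\binom{|S|}{i}
\leq\eps^{-\eps k}\sum_{i=0}^{|S|}\binom{|S|}{i}\eps^{i}
\leq\eps^{-\eps k}(1+\eps)^{(1+\eps)k}\leq2^{\eta k}.
\]
We try all of them.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abbasi}
F.~Abbasi, S.~Banerjee, J.~Byrka, P.~Chalermsook, A.~Gadekar, K.~Khodamoradi, D.~Marx, R.~Sharma, and J.~Spoerhase.
Parameterized approximation schemes for clustering with general norm objectives.
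In \emph{FOCS}, 2023.

\bibitem{AST}
N.~Alon, P.~Seymour, and R.~Thomas.
A separator theorem for nonplanar graphs.
\emph{Journal of the AMS}, 3(4):801--808, 1990.

\bibitem{Archer}
A.~Archer.
Two $O(\log^* k)$-approximation algorithms for the asymmetric $k$-center problem.
In \emph{IPCO}, 2001.

\bibitem{BP}
R.~Bourneuf and M.~Pilipczuk.
Bounding $\eps$-scatter dimension via metric sparsity.
arXiv:2410.10191, 2024.

\bibitem{BC}
R.~Browne and H.-C. Chang.
Single-criteria metric $r$-dominating set problem via minor-preserving support.
arXiv:2604.00219, 2026.

\bibitem{CH}
T.~M. Chan and S.~Har-Peled.
Approximation algorithms for maximum independent set of pseudo-disks.
\emph{Discrete \& Computational Geometry}, 48(2):373--392, 2012.

\bibitem{CGHKKKN}
J.~Chuzhoy, S.~Guha, E.~Halperin, S.~Khanna, G.~Kortsarz, R.~Krauthgamer, and J.~Naor.
Asymmetric $k$-center is $\log^* n$-hard to approximate.
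\emph{Journal of the ACM}, 52(4):538--551, 2005.

\bibitem{CKM}
V.~Cohen-Addad, P.~N. Klein, and C.~Mathieu.
Local search yields approximation schemes for $k$-means and $k$-median in Euclidean and minor-free metrics.
\emph{SIAM Journal on Computing}, 48(2):644--667, 2019.

\bibitem{Feldmann}
A.~E. Feldmann.
Fixed-parameter approximations for $k$-center problems in low highway dimension graphs.
\emph{Algorithmica}, 81(3):1031--1052, 2019.

\bibitem{FM}
A.~E. Feldmann and D.~Marx.
The parameterized hardness of the $k$-center problem in transportation networks.
\emph{Algorithmica}, 82(7):1989--2005, 2020.

\bibitem{FKS}
E.~Fox-Epstein, P.~N. Klein, and A.~Schild.
Embedding planar graphs into low-treewidth graphs with applications to efficient approximation schemes for metric problems.
In \emph{SODA}, 2019.

\bibitem{Frederickson}
G.~N. Frederickson.
Fast algorithms for shortest paths in planar graphs, with applications.
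\emph{SIAM Journal on Computing}, 16(6):1004--1022, 1987.

\bibitem{Gonzalez}
T.~F. Gonzalez.
Clustering to minimize the maximum intercluster distance.
\emph{Theoretical Computer Science}, 38:293--306, 1985.

\bibitem{GW}
I.~L. G{\o}rtz and A.~Wirth.
Asymmetry in $k$-center variants.
\emph{Theoretical Computer Science}, 361:188--199, 2006.

\bibitem{Harris}
T.~E. Harris.
A lower bound for the critical probability in a certain percolation process.
\emph{Proceedings of the Cambridge Philosophical Society}, 56:13--20, 1960.

\bibitem{HS}
D.~S. Hochbaum and D.~B. Shmoys.
A unified approach to approximation algorithms for bottleneck problems.
\emph{Journal of the ACM}, 33(3):533--550, 1986.

\bibitem{Kostochka}
A.~V. Kostochka.
Lower bound of the Hadwiger number of graphs by their average degree.
\emph{Combinatorica}, 4(4):307--316, 1984.

\bibitem{MP}
D.~Marx and M.~Pilipczuk.
Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams.
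In \emph{ESA}, 2015.

\bibitem{MR}
N.~H. Mustafa and S.~Ray.
Improved results on geometric hitting set problems.
\emph{Discrete \& Computational Geometry}, 44(4):883--895, 2010.

\bibitem{PV}
R.~Panigrahy and S.~Vishwanathan.
An $O(\log^* n)$ approximation algorithm for the asymmetric $p$-center problem.
\emph{Journal of Algorithms}, 27(2):259--268, 1998.

\bibitem{Plesnik}
J.~Plesn\'ik.
On the computational complexity of centers locating in a graph.
\emph{Aplikace Matematiky}, 25(6):445--452, 1980.

\bibitem{Thomason}
A.~Thomason.
An extremal function for contractions of graphs.
\emph{Mathematical Proceedings of the Cambridge Philosophical Society}, 95(2):261--265, 1984.

\bibitem{Vazirani}
V.~V. Vazirani.
\emph{Approximation Algorithms}.
Springer, 2001.

\end{thebibliography}

\end{document}
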